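\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Op}{\operatorname{Op}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Vlasov Limit with Integrable Forces]{On the Vlasov Limit of Fermions\\ with Arbitrary Integrable Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Vlasov equation from the Schr\"odinger dynamics of $N$ fermions in dimension $d\le 3$, in the joint mean field and classical limit, for every pair potential in $W^{1,1}+C^2_b$. The singular part of the force is only assumed to be integrable. There is no cutoff, and no condition on its sign, its symmetry under rotations, its pointwise size or the location of its singularities. Several species are allowed. The one-particle density operator converges in trace norm for as long as the Vlasov solution remains regular. The proof rests on a truncated relative entropy and on two operator inequalities, uniform in $N$, which follow from the Pauli principle.
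\end{abstract}

\keywords{Schr\"odinger equation, Vlasov equation, Fermions, Mean field limit, Classical limit, Singular potentials, Relative entropy}

\subjclass{82C10, 35Q83 (81V74, 81Q20)}

\maketitle

\section{Statement of the problem}

Consider $N$ fermions in $\bR^d$, with $d\in\{1,2,3\}$. Each particle carries an index $\alpha\in\{1,\ldots,q\}$, which may stand for a spin state or for a species. Suppose that the system has size $L$ and typical momentum $P$, and set $\eps:=\hbar/LP$. The exclusion principle prevents $N\eps^d$ from being large. We study the degenerate regime where this quantity is of order one, and we choose the unit $P$ so that
\begin{equation}\label{Scal}
(2\pi\eps)^dN=1\,.
\end{equation}
When the interaction energy is comparable to the kinetic energy, the Hamiltonian is, in dimensionless variables,
$$
H_N:=\sum_{j=1}^N\frac{|p_j|^2}{2\mu_{\alpha_j}}+\frac1N\sum_{1\le j<k\le N}V_{\alpha_j\alpha_k}(x_j-x_k)\,,\qquad p_j:=-i\eps\nabla_{x_j}\,.
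$$
The masses $\mu_\alpha$ are positive, and the real-valued potentials satisfy $V_{\alpha\beta}(x)=V_{\beta\alpha}(-x)$. The operator $H_N$ acts on the antisymmetric subspace of $\fH^{\otimes N}$, where $\fH:=L^2(\bR^d;\bC^q)$. A density operator $\rho_N$ on this subspace evolves according to
\begin{equation}\label{vN}
i\eps\partial_t\rho_N=[H_N,\rho_N]\,,\qquad\rho_N\big|_{t=0}=\rho_N^{in}\,.
\end{equation}
By \eqref{Scal}, the limit $N\to\infty$ is both a mean field limit and a classical limit.

\subsection{The Vlasov equation}

The phase space is $\Gamma:=\bR^d\times\bR^d\times\{1,\ldots,q\}$. We write $z=(x,\xi,\alpha)$, $|z|^2=|x|^2+|\xi|^2$ and $\la z\ra=(1+|z|^2)^{1/2}$. Integration in $dz$ includes the sum over $\alpha$. The expected limit of \eqref{vN} is
\begin{equation}\label{Vlas}
\left\{
\begin{aligned}
&\partial_tf+\mu_\alpha^{-1}\xi\cdot\nabla_xf+E[f]\cdot\nabla_\xi f=0\,,
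\\
&E[f](t,x,\alpha):=-\int_\Gamma\nabla V_{\alpha\alpha'}(x-x')f(t,z')dz'\,.
\end{aligned}
\right.
\end{equation}
The field $E[f]$ is given by an absolutely convergent integral, for bounded and rapidly decaying $f$, as soon as $\nabla V\in L^1+L^\infty$. Local integrability of the force is therefore the natural condition under which to ask for a derivation of \eqref{Vlas}.

\subsection{Singular forces in classical mechanics}

For Newton's equations, the mean field limit with Lipschitz forces is due to Braun and Hepp \cite{BrH} and to Dobrushin \cite{Do}. For independent initial data and no cutoff, it has been extended to singularities weaker than $|x|^{-1}$ in \cite{HJ}, to bounded forces in \cite{JW}, and to forces in $L^2_{loc}$ in \cite{BDJ}. Duerinckx and Jabin \cite{DJ1} have recently reached $L^{2-\eta}_{loc}$ with $\eta>0$ small. In dimension $3$ they also treat forces $|x|^{-b}$ with $b<9-\sqrt{51}$, for short times \cite{DJ2}. He and Lin \cite{HL1,HL2} have obtained the three-dimensional Coulomb and Newton forces on a short time interval. In dimension $3$, all these results remain far from the integrability threshold $b=3$.

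\subsection{Singular forces in quantum mechanics}

For fermions in the scaling \eqref{Scal}, the Vlasov equation was derived by Narnhofer and Sewell \cite{NS} for analytic potentials, and by Spohn \cite{Sp} for potentials of class $C^2$. Quantitative results for regular potentials can be found in \cite{EESY,BPS,BJPSS}, where the limit is the Hartree--Fock equation, and in \cite{GMP}, where $V\in C^{1,1}$ and $\eps$ is independent of $N$.

Much less is known for singular potentials. Porta, Rademacher, Saffirio and Schlein \cite{PRSS} treat the Coulomb potential, assuming bounds uniform in $\eps$ on the Hartree--Fock solution. Golse and Paul \cite{GP} treat it for monokinetic limits, which the Pauli principle excludes in the regime \eqref{Scal}. To our knowledge, the best unconditional result in this regime is that of Chong, Lafleche and Saffirio \cite{CLS}. It covers mixed states and the potentials $\pm|x|^{-a}$ with $a<\frac12$ in dimension $3$, whose forces belong to $L^2_{loc}$. For $\frac12\le a\le1$ it requires either a cutoff or a time interval that shrinks with $\eps$.

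\smallskip
Theorem \ref{T-Main} below shows that, for fermions, integrability of the force is enough.

\section{Main result}

Our only assumption on the interaction is
\begin{equation}\label{HypV}
V_{\alpha\beta}=V^s_{\alpha\beta}+V^b_{\alpha\beta}\,,\qquad V^s_{\alpha\beta}\in W^{1,1}(\bR^d)\,,\quad V^b_{\alpha\beta}\in C^2_b(\bR^d)\,.
\end{equation}
After symmetrization, both parts have the same symmetry as $V$. Norms of matrix-valued potentials are summed over $\alpha,\beta$. We write $\|\cdot\|_{tr}$ for the trace norm and $S(\rho):=-\Tr(\rho\log\rho)$ for the von Neumann entropy, and we set
$$
s(u):=-u\log u-(1-u)\log(1-u)\,,\qquad 0\le u\le1\,.
$$

Let $|z\ra$ be the coherent state centered at $z\in\Gamma$, and let
$$
\Op(a):=N\int_\Gamma a(z)|z\ra\la z|dz
$$
be the T\"oplitz operator with symbol $a$ (see Appendix \ref{A-Toep}). By \eqref{Scal}, $\Op(1)$ is the identity. Denote by $\rho_N^{\mathbf n}$ the $n$-particle marginal of $\rho_N$, with trace $1$, and set $\gamma_N:=N\rho_N^{\mathbf 1}$. The Husimi functions
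$$
m_n(z_1,\ldots,z_n):=N^n\la z_1,\ldots,z_n|\rho_N^{\mathbf n}|z_1,\ldots,z_n\ra
$$
are the marginals of a symmetric probability density on $\Gamma^N$. Their dependence on $N$ is left implicit. The Pauli principle $0\le\gamma_N\le1$ implies that $0\le m_1\le1$.

We consider two types of solutions of \eqref{Vlas}, corresponding to positive and to zero temperature. Set $F_1(u):=(1+e^u)^{-1}$ and $F_0(u):=\one_{u<0}$.

\begin{Def}\label{D-Reg}
Let $\theta\in\{0,1\}$. A regular solution of type $\theta$ on $[0,T]$ is a family of probability densities $f(t)=F_\theta(h(t))$ on $\Gamma$ such that, for some $M\ge1$,

\noindent
(R1) the field $E[f]$ is bounded by $M$, and is $M$-Lipschitz in $x$;

\noindent
(R2) the function $h$ is locally Lipschitz on $[0,T]\times\Gamma$, and satisfies a.e.
$$
\partial_th+\mu_\alpha^{-1}\xi\cdot\nabla_xh+E[f]\cdot\nabla_\xi h=0\,,\qquad h\ge\frac{|z|^2}M-M\,,\qquad|\nabla_{x,\xi}h|\le M\la z\ra\,;
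$$

\noindent
(R3) if $\theta=0$, then $\big|\{\xi:|h(t,x,\xi,\alpha)|<\eta\}\big|\le M\eta$ for all $t,x,\alpha$ and all $0<\eta\le1$.
\end{Def}

The characteristic flow of a regular solution is bi-Lipschitz and preserves $dz$. Hence the bounds on $h$ in (R2) hold, with a larger $M$, as soon as they hold at $t=0$, and integrals of functions of $h$ do not depend on $t$. Condition (R3) says that the density of states at the Fermi level is bounded. It holds, for instance, if $d\ge2$ and $h$ is uniformly convex in $\xi$, as one sees in polar coordinates centered at the minimum point.

\begin{Def}\label{D-Adm}
A sequence $\rho_N^{in}$ of fermionic density operators is admissible for a regular solution $f$ of type $\theta$ if
$$
\sup_N\Tr\big((|x_1|^2+|p_1|^2)\rho_N^{in}\big)<\infty\,,
$$
if $m_1(0)\to f(0)$ in the sense of distributions, and if, in the case $\theta=1$,
\begin{equation}\label{HypS}
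\varliminf_{N\to\infty}\frac1NS(\rho_N^{in})\ge\int_\Gamma s(f(0,z))dz\,.
\end{equation}
\end{Def}

Condition \eqref{HypS} says that $\rho_N^{in}$ has, to leading order, the largest entropy compatible with $f(0)$. When $\theta=0$, pure states such as Slater determinants are allowed. In neither case do we assume that $\rho_N^{in}$ is quasi-free, or that it satisfies commutator estimates.

Our first theorem contains all the information on the singular part of the potential that is used at the $N$-body level. We denote by $W_{12}$ the multiplication by $W_{\alpha_1\alpha_2}(x_1-x_2)$, and by $A_1$ the operator $A$ acting on the first particle.

\begin{Thm}[Two consequences of the Pauli principle]\label{T-Pauli}
Let $N\ge2$ satisfy \eqref{Scal}, let $W_{\alpha\beta}\in W^{1,1}(\bR^d)$ be real-valued, and let $\Psi\in\fH^{\otimes N}$ be antisymmetric and of class $H^1$.

\noindent
(1) There is a constant $C$, depending only on $d$ and $q$, such that
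$$
\la\Psi,|W_{12}|\Psi\ra\le C\|\nabla W\|_{L^1}\|\la p_1\ra\Psi\|^2\,.
$$
(2) For each real-valued $a\in C_c^\infty(\Gamma)$,
$$
\big|\la\Psi,[W_{12},\Op(a)_1]\Psi\ra\big|\le C_a\,\eps\,\|\nabla W\|_{L^1}\|\la p_1\ra\Psi\|^2\,.
$$
The constant $C_a$ is independent of $N$, $W$ and $\Psi$, and is bounded on bounded subsets of $C_c^\infty(\Gamma)$.
\end{Thm}

Statement (1) implies that $H_N$ is self-adjoint with form domain $H^1$ (see section \ref{SS-Mom}). Our main result is as follows.

\begin{Thm}\label{T-Main}
Let $d\le3$ and assume \eqref{Scal} and \eqref{HypV}. Let $f$ be a regular solution of \eqref{Vlas} on $[0,T]$, of either type, and let $\rho_N(t)$ solve \eqref{vN} with initial data admissible for $f$. Then, as $N\to\infty$,
\begin{equation}\label{ConvTr}
\sup_{0\le t\le T}\frac1N\big\|\gamma_N(t)-\Op(f(t))\big\|_{tr}\to0\,,
\end{equation}
and, for each $n\ge1$,
\begin{equation}\label{ConvHus}
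\sup_{0\le t\le T}\big\|m_n(t)-f(t)^{\otimes n}\big\|_{L^1(\Gamma^n)}\to0\,.
\end{equation}
\end{Thm}

There is no restriction on $T$ other than the regularity of $f$. For $\theta=1$, we prove in Appendix \ref{A-Exist} that every initial datum satisfying the bounds in (R2) has a regular solution for some time, and admissible quantum data, for every potential \eqref{HypV}. At positive temperature the result is therefore unconditional.

In dimension $3$, assumption \eqref{HypV} is satisfied by $\pm|x|^{-a}$ for all $0<a<2$. For attractive power laws this range is optimal, up to its endpoint, since $H_N$ is unbounded below when $a>2$. The assumption also allows mixtures with charges of both signs, anisotropic or oscillating singularities, and forces that are unbounded on every open set and belong to no $L^p_{loc}$ with $p>1$. Compared with \cite{CLS}, the admissible force singularities $|x|^{-b}$ are extended from $b<\frac32$ to $b<3$.

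On the other hand, Theorem \ref{T-Main} gives no rate of convergence, at variance with \cite{BPS,CLS}. It does not cover forces that are only measures. For $\theta=0$, the existence of a Vlasov solution satisfying (R1)--(R3) is an assumption, which we do not investigate here.

\smallskip
The proof is an instance of Yau's relative entropy method \cite{Y}. This method was applied to fermions by Nachtergaele and Yau \cite{NY}, who had to postulate a bound on large momenta, and to classical mean field limits by Jabin and Wang \cite{JW}. The ingredients which allow us to reach integrable forces are

\smallskip
\noindent
(a) a truncation of the entropy, in the spirit of Yudovich's argument \cite{Yu}, after which the forces acting on fast particles play no role, while slow particles have a bounded density by the Pauli principle;

\noindent
(b) the commutator bound in Theorem \ref{T-Pauli} (2), which removes the singular part of $V$ at a cost measured by $\|\nabla W\|_{L^1}$ alone;

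\noindent
(c) a conditioning on the measurement of at most $\sqrt N$ particles, which reduces the $N$-body entropy inequality to a one-body inequality.

\smallskip
The conditioning in (c) is adapted from Raghavendra and Tan \cite{RT} and from Brand\~ao and Harrow \cite{BH}. The use of the Pauli bound on Husimi functions follows the work on equilibrium states in \cite{FLS,LMT}. Theorem \ref{T-Pauli} (1) is akin to the many-fermion Hardy inequality of \cite{FHLS}, and is proved by a splitting of momenta similar to Rumin's \cite{Ru}.

The paper is organized as follows. Section \ref{S-Vlas} presents item (a) for the Vlasov equation itself. Theorem \ref{T-Pauli} is proved in section \ref{S-Pauli}, and Theorem \ref{T-Main} in section \ref{S-Main}. Appendix \ref{A-Exist} constructs solutions and initial data, and Appendix \ref{A-Toep} collects the facts on T\"oplitz operators that we use.

\section{Weak-Strong Uniqueness for the Vlasov Equation}\label{S-Vlas}

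We begin with the classical counterpart of Theorem \ref{T-Main}. Let $\cM$ be the set of measurable $m:\Gamma\to[0,1]$ such that
$$
\int m\,dz\le1\,,\qquad M_2(m):=\int|z|^2m\,dz<\infty\,.
$$
For $m\in\cM$, the field $E[m]$ is merely locally integrable, so that weak solutions of \eqref{Vlas} are not known to be transported by a flow. A single entropy inequality is a sufficient substitute.

\begin{Thm}\label{T-WS}
Assume \eqref{HypV}, and let $f$ be a regular solution of type $\theta$ on $[0,T]$. Let $t\mapsto g(t)\in\cM$ be a weakly continuous distributional solution of \eqref{Vlas}, with $g(0)=f(0)$, $\int g(t)dz=1$ and $\sup_tM_2(g(t))<\infty$. If $\theta=1$, assume further that $\int s(g(t))dz\ge\int s(f(0))dz$ for all $t$. Then $g=f$.
\end{Thm}

In the rest of the paper, $C$ denotes constants that depend only on the fixed data: $d$, $q$, $T$, $M$, $V$, $f$, the masses, and the moment bounds. Any further dependence is shown by a subscript.

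\subsection{The truncated entropy}

For $\ell\ge1$, set $h^\ell:=\min(h,\ell)$. For $m\in\cM$, define
$$
\cE_\ell(t,m):=\int\Big(h^\ell(m-f)-\theta\big(s(m)-s(f)\big)\Big)dz\,.
$$
On $\{h<\ell\}$, the integrand is
$$
\Phi:=\left\{
\begin{aligned}
&m\log\frac mf+(1-m)\log\frac{1-m}{1-f}&&\text{ if }\theta=1\,,
\\
&|h|\,|m-f|&&\text{ if }\theta=0\,.
\end{aligned}
\right.
$$
Set $u:=|m-f|$ and
$$
J(x):=\sum_\alpha\int\Big(\Phi\,\one_{h<\ell}+\tfrac12\ell\,u\,\one_{h\ge\ell}\Big)d\xi\,,\qquad\cJ_\ell(t,m):=\int J(x)dx\,.
$$
In both cases $f\le e^{-h}$. Hence, for $\ell\le\ell'$ and $m\in\cM$,
\begin{equation}\label{Mono}
\int(h^\ell-h^{\ell'})(m-f)dz\le\int(h-\ell)_+f\,dz\le Ce^{-\ell/2}\,.
\end{equation}

\begin{Lem}\label{L-Coer}
One has $\cJ_\ell(t,m)\le\cE_\ell(t,m)+Ce^{-\ell/12}(1+M_2(m))$.
\end{Lem}

\begin{proof}
For each $b\in\bR$, one has $s(m)\le bm+\log(1+e^{-b})\le bm+e^{-b}$. Choose $b=\frac12\ell+\nu|z|^2$ with $\nu=e^{-\ell/12}$. On $\{h\ge\ell\}$, the integrand of $\cE_\ell$ is then at least
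$$
\tfrac12\ell\,u-\tfrac32\ell f-\nu|z|^2m-e^{-\ell/2-\nu|z|^2}\,.
$$
Now $\int_{h\ge\ell}f\,dz\le Ce^{-\ell/2}$. The last term has integral $q(\pi/\nu)^de^{-\ell/2}\le Ce^{-\ell/4}$.
\end{proof}

\subsection{The quadratic term}

By (R2), there is a ball $B_\ell=\{|z|\le C\sqrt\ell\}$ containing the $1$-neighborhood of $\{h(t)<\ell\}$ for all $t$. Set
$$
u_0(x):=\sum_\alpha\int u\,d\xi\,,\qquad u_1(x):=\sum_\alpha\int\one_{B_\ell}\la z\ra u\,d\xi\,.
$$

\begin{Lem}\label{L-Quad}
For all $m\in\cM$ and a.e. $x,y\in\bR^d$,
\begin{equation}\label{Quad1}
u_1(x)u_0(y)\le C\ell\,\big(J(x)+J(y)\big)\,.
\end{equation}
Moreover
\begin{equation}\label{Quad2}
\|m-f\|_{L^1}^2\le C\cJ_\ell\,,\qquad\|u_1\|_{L^1}\|u_0\|_{L^1}\le C\cJ_\ell\,.
\end{equation}
\end{Lem}

\begin{proof}
We claim that $\lambda u\le\Phi+R(\lambda)$ for each $\lambda>0$, where
$$
R(\lambda):=\min(\lambda,\lambda^2e^{\lambda-h})\ \text{ if }\theta=1\,,\qquad R(\lambda):=\lambda\one_{|h|<\lambda}\ \text{ if }\theta=0\,.
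$$
For $\theta=0$, this follows from $u\le1$. For $\theta=1$, it follows from $u\le1$ and from Fenchel's inequality
$$
\pm\lambda(m-f)\le\Phi+\log(1-f+fe^{\pm\lambda})\mp\lambda f\le\Phi+f(e^{\pm\lambda}-1\mp\lambda)\,.
$$

We use this with $\lambda=\tau$ and with $\lambda=\tau\la z\ra$. If $0<\tau\le1$, then
\begin{equation}\label{SmallTau}
\sup_{x,\alpha}\int R(\tau\la z\ra)d\xi+\int R(\tau\la z\ra)dz\le C\tau^2\,,
\end{equation}
and the same bound holds for $R(\tau)$, since $R$ is nondecreasing. Indeed, for $\theta=1$, this is a consequence of (R2). For $\theta=0$, the set $\{|h|<\tau\la z\ra\}$ lies in a fixed ball, hence in $\{|h|<C\tau\}$, and (R3) applies.

If $\tau\ge1$, we use $R(\lambda)\le\lambda$ where $h\le2\lambda$, and $R(\lambda)\le\lambda^2e^{-h/2}$ elsewhere. The first region lies in $\{|z|^2\le C\tau\}$ for $\lambda=\tau$, and in $\{|z|\le C\tau\}$ for $\lambda=\tau\la z\ra$. Since $d\le3$,
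$$
\int R(\tau)d\xi\le C\tau^{5/2}\,,\qquad\int R(\tau\la z\ra)d\xi\le C\tau^5\,.
$$

Integrate $\lambda u\le\Phi+R(\lambda)$ in $\xi$ over $\{h<\ell\}$, divide by $\tau$ and optimize in $\tau$. On $\{h\ge\ell\}$, use the definition of $J$. This gives
\begin{equation}\label{u0u1}
u_0\le C\big(J^{1/2}+J^{3/5}+\ell^{-1}J\big)\,,\qquad u_1\le C\big(J^{1/2}+J^{4/5}+\ell^{-1/2}J\big)\,.
\end{equation}
Since $u\le1$ and $d\le3$, one also has $u_1\le C\ell^2$. Separating the cases $J\le\ell^{5/2}$ and $J>\ell^{5/2}$, we find that
$$
u_1\le C\min\big(\ell^2,J^{1/2}+J^{4/5}\big)\,.
$$
Let $J_*:=\max(J(x),J(y))$. If $J_*\le1$, then $u_1(x)u_0(y)\le CJ_*$. If $J_*\ge1$, then
$$
u_1(x)u_0(y)\le C\big(\ell^2J_*^{4/5}\big)^{1/2}J_*^{3/5}+C\ell^2\cdot\ell^{-1}J_*\le C\ell J_*\,.
$$
This proves \eqref{Quad1}.

Integrating in $z$ instead of $\xi$, and using \eqref{SmallTau} with $\tau=\min(1,\cJ_\ell^{1/2})$, we obtain $\|u_0\|_{L^1}+\|u_1\|_{L^1}\le C(\cJ_\ell^{1/2}+\cJ_\ell)$. Since $\|u_0\|_{L^1}=\|m-f\|_{L^1}\le2$, this implies \eqref{Quad2}.
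\end{proof}

\subsection{The entropy production}\label{SS-Prod}

Let $\zeta_r$ be an even nonnegative mollifier supported in the ball of radius $r$, in $\bR^d$ or in $\bR^{2d}$. For $0<r\le1$, set
$$
V^r:=\zeta_r*V^s+V^b\in C^2_b\,,\qquad W^r:=V-V^r\,,
$$
and set $V^0:=V$, $W^0:=0$. Then $\|\nabla W^r\|_{L^1}\to0$ as $r\to0$. Let $E^r[m]$ be the field \eqref{Vlas} computed with $V^r$. For $0<\delta\le1$, our test function is
\begin{equation}\label{Test}
a(t):=\zeta_\delta*(h^\ell(t)-\ell)\,.
\end{equation}
It is supported in $B_\ell$, is Lipschitz in $t$, and stays in a bounded subset of $C_c^\infty(\Gamma)$ for fixed $\ell$ and $\delta$. Moreover
\begin{equation}\label{TestB}
|\nabla a|\le C\la z\ra\one_{B_\ell}\,,\qquad|a-(h^\ell-\ell)|\le C_\ell\delta\,.
\end{equation}
Define
$$
\Pi^r(t,m):=\int\big(\partial_ta+\mu_\alpha^{-1}\xi\cdot\nabla_xa+E^r[m]\cdot\nabla_\xi a\big)m\,dz\,.
$$

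\begin{Prop}\label{P-Prod}
There exist $C_0>0$, and functions $\kappa_{\ell,\delta}\ge0$ tending to $0$ in $L^1(0,T)$ as $\delta\to0$ for each $\ell$, such that
$$
\Pi^r(t,m)\le C_0\ell\,\cJ_\ell(t,m)+\kappa_{\ell,\delta}(t)+C_\ell\|\nabla W^r\|_{L^1}
$$
for a.e. $t$, all $r\in[0,1]$ and all $m\in\cM$.
\end{Prop}

\begin{proof}
Let $X:=(\mu_\alpha^{-1}\xi,E[f])$ and $\beta_\delta(t,x,\alpha):=\int\nabla_\xi a\,f\,d\xi$. Then
$$
\begin{aligned}
\Pi^r(t,m)=&\int(\partial_ta+X\cdot\nabla a)m\,dz+\int(E^r[f]-E[f])\cdot\nabla_\xi a\,m\,dz
\\
&+\int E^r[m-f]\cdot\nabla_\xi a\,(m-f)dz+\sum_\alpha\int E^r[m-f]\cdot\beta_\delta\,dx\,.
\end{aligned}
$$
Since $\partial_th^\ell+X\cdot\nabla h^\ell=0$ and $X$ is Lipschitz in $z$,
$$
|\partial_ta+X\cdot\nabla a|(z)=\Big|\int\zeta_\delta(z-z')(X(z)-X(z'))\cdot\nabla h^\ell(z')dx'd\xi'\Big|\le C_\ell\delta\,.
$$
This bounds the first term. The second is at most $C_\ell\|\nabla W^r\|_{L^1}$, because $\int f\,d\xi$ is bounded. By \eqref{TestB} and Lemma \ref{L-Quad}, the third is at most
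$$
C\iint|\nabla V^r(x-y)|u_1(x)u_0(y)dxdy\le C\big(\ell\|\nabla V^s\|_{L^1}+\|\nabla V^b\|_{L^\infty}\big)\cJ_\ell\,.
$$

For the last term, observe that $f\nabla_\xi h^\ell=\nabla_\xi G(h)$, where $G(v):=-\int_{\min(v,\ell)}^\ell F_\theta$. The function $G(h)$ is Lipschitz with compact support, so that $\int f\nabla_\xi h^\ell d\xi=0$. Since $\nabla a\to\nabla h^\ell$ in $L^1((0,T)\times\Gamma)$, we conclude that $\beta_\delta\to0$ in $L^1_{t,x}$ as $\delta\to0$, while $|\beta_\delta|\le C_\ell$. As $\|m-f\|_{L^1}\le2$, the last term is bounded, for each $\Lambda\ge1$ and uniformly in $r$, by
$$
C_\ell\big\|\nabla V^s\,\one_{|\nabla V^s|>\Lambda}\big\|_{L^1}+C\Lambda\|\beta_\delta(t)\|_{L^1}\,.
$$
It remains to let $\Lambda\to\infty$ slowly enough as $\delta\to0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T-WS}}

The growth rate $C_0\ell$ is compensated by the exponential smallness of the truncation error. We state this in a form that also applies to the $N$-body problem.

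\begin{Lem}\label{L-Osg}
Let $D^N_\ell\in C([0,T])$ for $N\ge1$ and $\ell\ge1$. Assume that, for some $C_0,C_1>0$,

\noindent
(i) $D^N_\ell\le D^N_{\ell'}+C_1e^{-\ell/2}$ whenever $\ell\le\ell'$;

\noindent
(ii) $\varlimsup_ND^N_\ell(0)\le0$ for each $\ell$;

\noindent
(iii) for each $\ell$, as $N\to\infty$ and uniformly in $0\le t_0\le t\le T$,
$$
D^N_\ell(t)\le D^N_\ell(t_0)+C_0\ell\int_{t_0}^t\big(D^N_\ell(t')+C_1e^{-\ell/12}\big)dt'+o(1)\,.
$$
Then $\varlimsup_N\sup_{[0,T]}D^N_\ell\le C_1e^{-\ell/2}$ for each $\ell$.
\end{Lem}

\begin{proof}
Suppose that the conclusion holds on $[0,t_0]$ for all $\ell$. By (ii), this is true for $t_0=0$. Let $t_1:=\min(T,t_0+1/(24C_0))$. Gronwall's inequality, applied to $D^N_{\ell'}+C_1e^{-\ell'/12}$, gives
$$
\varlimsup_N\sup_{[t_0,t_1]}D^N_{\ell'}\le2C_1e^{-\ell'/12}e^{\ell'/24}\,.
$$
Insert this in (i) and let $\ell'\to\infty$. The conclusion follows on $[0,t_1]$, with the same constant, and $T$ is reached in finitely many steps.
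\end{proof}

To prove Theorem \ref{T-WS}, set $D_\ell(t):=\int h^\ell(g-f)dz$. The entropy assumption gives $\cE_\ell(t,g(t))\le D_\ell(t)$.Test the equation for $g$ against $a$, apply Proposition \ref{P-Prod} with $r=0$ and Lemma \ref{L-Coer}, and let $\delta\to0$. Since $\int h^\ell f\,dz$ is constant, this gives (iii). Condition (i) is \eqref{Mono}, and $D_\ell(0)=0$.

Lemmas \ref{L-Osg} and \ref{L-Coer}, together with \eqref{Quad2}, show that $\|g(t)-f(t)\|_{L^1}^2\le Ce^{-\ell/12}$ for all $\ell$. Hence $g=f$. \qed

\section{Proof of Theorem \ref{T-Pauli}: Consequences of the Pauli Principle}\label{S-Pauli}

The exclusion principle is used in the following form.

\begin{Lem}\label{L-Pauli}
Let $\phi,\phi'\in\fH^{\otimes N}$ be antisymmetric in the $N-1$ particles other than the second. Let $B$ act on the first particle as a trace class operator $B(y)$ depending measurably on $y=(x_2,\alpha_2)$. Then
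$$
|\la\phi,B\phi'\ra|\le\frac1{N-1}\sup_y\|B(y)\|_{tr}\|\phi\|\,\|\phi'\|\,.
$$
\end{Lem}

\begin{proof}
Fix $y$ and write $B(y)=\sum_kb_k|v_k\ra\la v'_k|$, with unit vectors $v_k,v'_k$ and singular values $b_k$. Contracting the first variable of an antisymmetric $(N-1)$-particle function against a unit vector multiplies its norm by at most $(N-1)^{-1/2}$. Sum over $k$, and apply the Cauchy--Schwarz inequality in $y$.
\end{proof}

\subsection{The bound on the potential energy}

Let $P_0:=\one_{|p|\le1}$, and $P_L:=\one_{2^{L-1}<|p|\le2^L}$ for $L\ge1$. A superscript indicates the particle on which a projection acts. Then
$$
\Psi=\sum_{L\ge0}\big(P^1_{\le L}P^2_L+P^1_LP^2_{<L}\big)\Psi\,.
$$
Let $\Omega\subset\bR^d$ have finite positive measure, and set $\chi:=\one_\Omega(x_1-x_2)$. By \eqref{Scal}, the nonnegative operator $P_{\le L}\one_\Omega(\cdot-y)P_{\le L}$ has trace $CN2^{dL}|\Omega|$. Lemma \ref{L-Pauli}, applied with $\phi=\phi'=P^2_L\Psi$, and the trivial bound $\chi\le1$, give
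$$
\|\chi P^1_{\le L}P^2_L\Psi\|^2\le C\min(1,2^{dL}|\Omega|)\|P^2_L\Psi\|^2\,.
$$
The other term is treated by exchanging the two particles. Hence
$$
\|\chi\Psi\|\le C\sum_{L\ge0}2^{-L}\min(1,2^{dL}|\Omega|)^{1/2}\|\la p_1\ra\Psi\|\le C|\Omega|^{\frac{d-1}{2d}}\|\la p_1\ra\Psi\|\,.
$$
For $d\le2$, the last inequality follows from $\min(1,v)\le v^{(d-1)/d}$. For $d=3$, split the sum at $2^{3L}|\Omega|=1$. Both parts are geometric series, bounded by $C|\Omega|^{1/3}$.

Apply this to the sets $\Omega_\lambda:=\{|W_{\alpha\beta}|>\lambda\}$ and integrate in $\lambda$. By the isoperimetric inequality and the coarea formula,
$$
\int_{\{\lambda>0\,:\,|\Omega_\lambda|>0\}}|\Omega_\lambda|^{\frac{d-1}d}d\lambda\le C\|\nabla W_{\alpha\beta}\|_{L^1}\,.
$$
Summing over $\alpha,\beta$ proves statement (1).

\subsection{The commutator: low frequencies}

The operator $A:=\Op(a)$ is diagonal in $\alpha$. We may therefore treat each entry $W_{\alpha\beta}$ separately, and we omit the indices. By \eqref{Kernel}, the integral kernel of $A$ is
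$$
A(x,x')=\eps^{-d}k\Big(\frac{x+x'}2,\frac{x-x'}\eps\Big)\,,
$$
where $k$ stays in a bounded subset of $\cS(\bR^{2d})$ as $\eps$ varies.

Choose a real-valued $\varphi\in\cS(\bR^d)$ whose Fourier transform equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Write $\varphi_\lambda:=\lambda^{-d}\varphi(\cdot/\lambda)$, and set
$$
W_0:=W*\varphi_\eps\,,\qquad W_L:=W*(\varphi_{2^{-L}\eps}-\varphi_{2^{1-L}\eps})\quad\text{ for }L\ge1\,.
$$
The series $\sum_LW_L$ converges to $W$ in $W^{1,1}\subset L^{d/(d-1)}$. Since $d\le3$, Sobolev's inequality shows that it converges in the sense of quadratic forms on $H^1$. Both $\Psi$ and $A_1\Psi$ belong to $H^1$, so that we can estimate the series term by term.

The mean value formula shows that
$$
\frac1\eps[W_0(\cdot-y),A]=\int_0^1\int_{\bR^d}\nabla W(v-y)\cdot T_{\tau,v}\,dv\,d\tau\,,
$$
where $T_{\tau,v}$ has kernel $\varphi_\eps(x'+\tau(x-x')-v)\frac{x-x'}\eps A(x,x')$. After the unitary change of variables $x=v+\eps X$, this kernel becomes
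$$
\eps^{-d}\varphi(X'+\tau Y)\,Y\,k\big(v+\tfrac12\eps(X+X'),Y\big)\,,\qquad Y:=X-X'\,.
$$
Apart from the factor $\eps^{-d}=(2\pi)^dN$, this function of $(X,X')$ is bounded in $\cS(\bR^{2d})$, uniformly in $\tau$, $v$ and $\eps$. Such kernels have bounded trace norms. Hence
$$
\sup_y\|[W_0(\cdot-y),A]\|_{tr}\le C_aN\eps\|\nabla W\|_{L^1}\,.
$$
By Lemma \ref{L-Pauli}, the contribution of $W_0$ is at most $C_a\eps\|\nabla W\|_{L^1}\|\Psi\|^2$.

\subsection{The commutator: high frequencies}

For $L\ge1$, we estimate $\la\Psi,W_L(x_1-x_2)A_1\Psi\ra$. The other half of the commutator is its complex conjugate.

The Fourier transform of $\varphi-\varphi_2$ vanishes near the origin, so that $\varphi-\varphi_2=\operatorname{div}\sigma$ for some Schwartz vector field $\sigma$. Therefore
\begin{equation}\label{WL}
W_L(x-y)=2^{-L}\eps\int\nabla W(v-y)\cdot\sigma_{2^{-L}\eps}(x-v)dv\,.
\end{equation}
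The change of variables $x=v+\eps X$ turns $\sigma_{2^{-L}\eps}(\cdot-v)A$ into $\eps^{-d}\sigma_{2^{-L}}(X)\tilde A$, where $\tilde A$ has kernel $k(v+\frac12\eps(X+X'),X-X')$. Write
$$
\sigma_{2^{-L}}\tilde A=\Big(\sigma_{2^{-L}}\la X\ra^2(1-\Delta)^{-1}\Big)\Big((1-\Delta)\la X\ra^{-2}\tilde A\Big)\,.
$$
Since $\la\cdot\ra^{-2}\in L^2(\bR^d)$ for $d\le3$, both factors are Hilbert--Schmidt operators. Their norms are at most $C2^{dL/2}$ and $C_a$ respectively. With \eqref{WL}, this gives
\begin{equation}\label{TrWL}
\sup_y\|W_L(\cdot-y)A\|_{tr}\le C_aN\eps\,2^{(d/2-1)L}\|\nabla W\|_{L^1}\,.
\end{equation}

This bound is not summable in $L$ when $d\ge2$. The missing decay comes from the recoil of the second particle. Multiplication by $W_L(x_1-x_2)$ changes $p_2$ by at least $2^{L-1}$. Hence $QW_L(x_1-x_2)Q=0$ for $Q:=\one_{|p_2|<2^{L-2}}$. As $Q$ commutes with $A_1$,
$$
\la\Psi,W_LA_1\Psi\ra=\la(1-Q)\Psi,W_LA_1\Psi\ra+\la Q\Psi,W_LA_1(1-Q)\Psi\ra\,.
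$$
The vectors $Q\Psi$ and $(1-Q)\Psi$ are antisymmetric in the particles other than the second, and $\|(1-Q)\Psi\|\le2^{2-L}\|\la p_1\ra\Psi\|$. By Lemma \ref{L-Pauli} and \eqref{TrWL},
$$
|\la\Psi,W_LA_1\Psi\ra|\le C_a\eps\,2^{(d/2-2)L}\|\nabla W\|_{L^1}\|\la p_1\ra\Psi\|^2\,.
$$
This is summable for $d\le3$, and statement (2) follows. \qed

\section{Proof of Theorem \ref{T-Main}}\label{S-Main}

\subsection{Bounds on the moments}\label{SS-Mom}

Write $V=V^r+W^r$ as in section \ref{SS-Prod}. Fix $r$ small, independently of $N$. By Theorem \ref{T-Pauli} (1), the interaction energy is then bounded in absolute value by half of the kinetic energy plus $CN$.

By the KLMN theorem, $H_N$ is self-adjoint on the antisymmetric subspace, with form domain $H^1$. Conservation of energy gives $\Tr(|p_1|^2\rho_N(t))\le C$. Since the potential commutes with functions of the positions, the time derivative of $\Tr(|x_1|^2\rho_N)$ is at most $C\Tr((|x_1|^2+|p_1|^2)\rho_N)$. (This is justified by replacing $|x|^2$ with $|x|^2/(1+\eta|x|^2)$ and letting $\eta\to0$.) Hence
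\begin{equation}\label{Mom}
\sup_N\sup_{0\le t\le T}\Big(\Tr\big((|x_1|^2+|p_1|^2)\rho_N(t)\big)+M_2(m_1(t))\Big)\le C\,.
\end{equation}

\subsection{The dynamics of the Husimi function}

\begin{Lem}\label{L-Hus}
Let $a$ be given by \eqref{Test}, and let $0<r\le1$. For $0\le t_0\le t\le T$,
$$
\begin{aligned}
\Big[\int a\,m_1dz\Big]_{t_0}^t=&\int_{t_0}^t\int(\partial_ta+\mu_\alpha^{-1}\xi\cdot\nabla_xa)m_1\,dzdt'
\\
&-\int_{t_0}^t\iint\nabla V^r_{\alpha\alpha'}(x-x')\cdot\nabla_\xi a(z)\,m_2(z,z')\,dzdz'dt'+\mathcal R\,,
\end{aligned}
$$
where $|\mathcal R|\le C_{\ell,\delta}\|\nabla W^r\|_{L^1}+C_{\ell,\delta,r}\sqrt\eps$.
\end{Lem}

\begin{proof}
Let $A:=\Op(a)$, so that $\int a\,m_1dz=\Tr(A_1\rho_N)$. The operator $A_1+\ldots+A_N$ preserves the form domain of $H_N$. Hence, for a.e. $t$ and in the sense of quadratic forms,
$$
\frac d{dt}\Tr(A_1\rho_N)=\Tr\Big(\Big(\partial_tA_1+\frac i\eps\Big[\frac{|p_1|^2}{2\mu_{\alpha_1}}+\frac{N-1}N(V^r_{12}+W^r_{12}),A_1\Big]\Big)\rho_N\Big)\,.
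$$
Apply Theorem \ref{T-Pauli} (2) to each eigenvector of $\rho_N$, and use \eqref{Mom}. The contribution of $W^r$ is at most $C_{\ell,\delta}\|\nabla W^r\|_{L^1}$. The other two commutators are given by Lemma \ref{L-Comm}.
\end{proof}

\subsection{Conditioning on a few particles}

Fix $t$, let $N$ be large, and let $0\le k\le\sqrt N$. Let $\omega=(z_1,\ldots,z_k)$ be random with density $m_k$, and denote the expectation by $\bE$. Normalizing the partial matrix element $\la z_1,\ldots,z_k|\rho_N|z_1,\ldots,z_k\ra$ gives a density operator $\rho^\omega$ of $N-k$ fermions. Let $\gamma^\omega$ be its one-particle operator, with trace $N-k$, and set
$$
m^\omega(z):=\la z|\gamma^\omega|z\ra\,.
$$
Then $0\le m^\omega\le1$ by the Pauli principle, and
\begin{equation}\label{Cond}
m_{k+1}(\omega,z)=\frac N{N-k}m_k(\omega)m^\omega(z)\,,\qquad\bE m^\omega=\Big(1-\frac kN\Big)m_1\,.
\end{equation}
In particular, $m^\omega\in\cM$ almost surely.

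\begin{Lem}\label{L-Cond}
For each $k\le\sqrt N$,
\begin{equation}\label{CondS}
\bE\int s(m^\omega)dz\ge\frac1NS(\rho_N^{in})-C\frac{\log N}{\sqrt N}\,.
\end{equation}
Moreover, there exists $k\le\sqrt N$, depending on $t$ and $N$, such that
\begin{equation}\label{CondF}
\big\|m_2-\bE(m^\omega\otimes m^\omega)\big\|_{L^1}\le CN^{-1/4}\,.
\end{equation}
\end{Lem}

\begin{proof}
Let $(z_1,\ldots,z_N)$ have density $m_N$. Let $e_k$ be the differential entropy of $z_{k+1}$ conditionally on $z_1,\ldots,z_k$. By \eqref{Mom}, $e_0\le C$. By \eqref{Cond}, the conditional density is at most $2$ when $k\le N/2$, so that $e_k\ge-\log2$.

By symmetry of $m_N$, the difference $e_k-e_{k+1}$ is the mutual information of $z_{k+1}$ and $z_{k+2}$ conditionally on $\omega$. These differences are nonnegative and have a bounded sum. Hence one of them, with $k\le\sqrt N$, is at most $CN^{-1/2}$.

For this $k$, Pinsker's inequality shows that the conditional law of $(z_{k+1},z_{k+2})$ is within $CN^{-1/4}$ of the product of its marginals, in $L^1$ norm and on average over $\omega$. Together with \eqref{Cond}, this gives \eqref{CondF}.

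To prove \eqref{CondS}, we use the subadditivity of the von Neumann entropy and the monotonicity of the relative entropy under measurements \cite{OP}. Subadditivity and \eqref{BL} give
$$
S(\rho_N^{\mathbf n})\le nS(\rho_N^{\mathbf 1})\le n(\log N+e_0)\,,
$$
so that all the entropies below are finite. Measuring the first $k$ particles cannot increase their mutual information with the others:
$$
S(\rho_N^{\mathbf{N-k}})-\bE S(\rho^\omega)\le S(\rho_N^{\mathbf k})+S(\rho_N^{\mathbf{N-k}})-S(\rho_N)\,.
$$
Since $S(\rho_N)=S(\rho_N^{in})$, we obtain $\bE S(\rho^\omega)\ge S(\rho_N^{in})-Ck\log N$. Finally
\begin{equation}\label{Sgamma}
S(\rho^\omega)\le\Tr s(\gamma^\omega)\le N\int s(m^\omega)dz\,.
\end{equation}
Indeed, $S(\rho^\omega)$ is at most the Shannon entropy of the joint law of the occupation numbers in an eigenbasis of $\gamma^\omega$. The first inequality follows by subadditivity, and the second is \eqref{BL}.
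\end{proof}

\subsection{The entropy estimate}

Set
$$
D^N_\ell(t):=\int h^\ell(t)\big(m_1(t)-f(t)\big)dz-\theta\Big(\frac1NS(\rho_N^{in})-\int s(f(0))dz\Big)\,.
$$
Since $\int s(f)dz$ is constant in time, \eqref{Cond} and \eqref{CondS} imply that
$$
\bE\,\cE_\ell(t,m^\omega)\le D^N_\ell(t)+C_\ell\frac{\log N}{\sqrt N}\,.
$$
By Lemma \ref{L-Coer} and \eqref{Mom}, there is a constant $C_1$ such that, for all $t$ and all $k\le\sqrt N$,
\begin{equation}\label{EJ}
\bE\,\cJ_\ell(t,m^\omega)\le D^N_\ell(t)+C_1e^{-\ell/12}+C_\ell\frac{\log N}{\sqrt N}\,.
\end{equation}

We check the assumptions of Lemma \ref{L-Osg}. Condition (i) is \eqref{Mono}, after increasing $C_1$ if necessary. Condition (ii) follows from Definition \ref{D-Adm}, because $h^\ell(0)-\ell$ is continuous with compact support, and $m_1$ and $f$ have the same mass.

For (iii), recall that $\int h^\ell f\,dz$ is constant. By \eqref{TestB},
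$$
D^N_\ell(t)-D^N_\ell(t_0)\le\Big[\int a\,m_1dz\Big]_{t_0}^t+C_\ell\delta\,.
$$
At each time $t'$, choose $k$ so that \eqref{CondF} holds. Since $\nabla V^r$ is bounded, the integrand at time $t'$ in Lemma \ref{L-Hus} differs from $\bE\,\Pi^r(t',m^\omega)$ by at most $C_{\ell,\delta,r}N^{-1/4}$. Proposition \ref{P-Prod} and \eqref{EJ} bound this expectation by a quantity which no longer involves $k$. Integrating in time,
$$
\begin{aligned}
D^N_\ell(t)\le{}&D^N_\ell(t_0)+C_0\ell\int_{t_0}^t\big(D^N_\ell(t')+C_1e^{-\ell/12}\big)dt'
\\
&+C_\ell\delta+\|\kappa_{\ell,\delta}\|_{L^1}+C_{\ell,\delta}\|\nabla W^r\|_{L^1}+C_{\ell,\delta,r}\big(\sqrt\eps+N^{-1/4}\big)\,.
\end{aligned}
$$
The first line depends neither on $r$ nor on $\delta$. The second vanishes if we let $N\to\infty$, then $r\to0$, and then $\delta\to0$. This proves (iii).

By Lemma \ref{L-Osg}, \eqref{EJ} and \eqref{Quad2}, for each fixed $k\ge0$ and each $\ell$,
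$$
\varlimsup_{N\to\infty}\sup_{0\le t\le T}\bE\|m^\omega-f\|_{L^1}^2\le Ce^{-\ell/12}\,.
$$
The left hand side does not depend on $\ell$, and is therefore $0$. By \eqref{Cond},
$$
\|m_{k+1}-m_k\otimes f\|_{L^1}\le\bE\|m^\omega-f\|_{L^1}+\frac kN\,,
$$
and \eqref{ConvHus} follows by induction on $n$.

\subsection{From Husimi functions to the trace norm}

Set $\phi_z:=(\gamma_N-m_1(z))|z\ra$. Thus $\|\phi_z\|^2$ is the variance of $\gamma_N$ in the state $|z\ra$. We claim that
\begin{equation}\label{Var}
\sup_{0\le t\le T}\int\|\phi_z\|^2dz\to0\,.
\end{equation}
If $\theta=0$, then $f$ takes only the values $0$ and $1$, and $\|\phi_z\|^2\le m_1(1-m_1)\le|m_1-f|$. Thus \eqref{Var} follows from \eqref{ConvHus}.

If $\theta=1$, the bound $s''\le-4$ gives $2\|\phi_z\|^2\le s(m_1(z))-\la z|s(\gamma_N)|z\ra$. Integrating, and using \eqref{Sgamma} with $k=0$,
$$
2\int\|\phi_z\|^2dz\le\int s(m_1)dz-\frac1NS(\rho_N^{in})\,.
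$$
On the other hand, Lemma \ref{L-Coer} implies that
$$
\int s(m_1)dz\le\int s(f(0))dz+C_\ell\|m_1-f\|_{L^1}+Ce^{-\ell/12}\,.
$$
Let $N\to\infty$, using \eqref{HypS} and \eqref{ConvHus}, and then let $\ell\to\infty$. This proves \eqref{Var}.

For $\Lambda\ge1$, write
$$
\gamma_N-\Op(m_1)=N\int_{|z|\le\Lambda}|\phi_z\ra\la z|dz+\gamma_N\Op(\one_{|z|>\Lambda})-\Op(m_1\one_{|z|>\Lambda})\,.
$$
Since $0\le\Op(\one_{|z|>\Lambda})\le1$, the Cauchy--Schwarz inequality bounds the trace norm of the second term by $N(\int_{|z|>\Lambda}m_1dz)^{1/2}$. With \eqref{Mom}, we conclude that
$$
\frac1N\|\gamma_N-\Op(f)\|_{tr}\le C\Lambda^d\Big(\int\|\phi_z\|^2dz\Big)^{1/2}+\frac C\Lambda+\|m_1-f\|_{L^1}\,.
$$
Letting $N\to\infty$ and then $\Lambda\to\infty$ gives \eqref{ConvTr}, and completes the proof of Theorem \ref{T-Main}. \qed

\appendix

\section{Regular solutions and admissible data}\label{A-Exist}

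\begin{Prop}
Assume \eqref{HypV}. Let $h^{in}$ be locally Lipschitz on $\Gamma$ and satisfy the two bounds in (R2). Assume that $f^{in}:=F_1(h^{in})$ has integral $1$. Then, for some $T>0$, there is a regular solution of type $1$ on $[0,T]$ with $f(0)=f^{in}$, and there is an admissible sequence $\rho_N^{in}$.
\end{Prop}

\begin{proof}
Consider the fields $E$ on $[0,T]$ that are bounded by $\Lambda$ and $\Lambda$-Lipschitz in $x$, and let $Y^E_t$ be the backward characteristic flow. If $T$ is small in terms of $\Lambda$, then $Y_t^E$ is $2$-Lipschitz and $|Y^E_t(z)-z|\le\frac12\la z\ra$. Hence $f^E:=f^{in}\circ Y^E_t$ satisfies
$$
f^E+|\nabla f^E|\le Ce^{-|z|^2/C}\,,\qquad|f^E-f^{E'}|\le CT\|E-E'\|_{L^\infty}e^{-|z|^2/C}\,,
$$
with $C$ independent of $\Lambda$. By \eqref{HypV}, the field $E[f^E]$ is bounded in $W^{1,\infty}$ by a constant independent of $\Lambda$. Choose $\Lambda$ equal to this constant. For small $T$, the map $E\mapsto E[f^E]$ is a contraction in $L^\infty$, and its fixed point gives the solution.

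Let $\lambda_j\in(0,1)$ and $v_j$ be the eigenvalues and eigenvectors of $\gamma:=\Op(f^{in})$, so that $\sum_j\lambda_j=N$. Let $\nu_j$ be independent Bernoulli variables with means $\lambda_j$. When a sum of independent Bernoulli variables has an integer mean, this mean is a most probable value \cite{Da}. (For an infinite sum, replace the tail by a single Bernoulli variable with the same mean, and pass to the limit.) The variance of $\sum_j\nu_j$ is at most $N$, so that the event $\mathcal A:=\{\sum_j\nu_j=N\}$ has probability at least $1/(C\sqrt N)$.

Let $\rho_N^{in}$ be the mixture of the Slater determinants $\bigwedge_{\nu_j=1}v_j$, weighted by the law of $(\nu_j)$ conditioned on $\mathcal A$. By the Cauchy--Schwarz inequality, conditioning changes the mean of $\sum_jc_j\nu_j$ by $O(N^{3/4})$ whenever $\sum_j\lambda_j(1-\lambda_j)c_j^2\le CN$. We use this three times.

First, take $c_j=\la v_j,\Op(a)v_j\ra$ with $a\in C_c^\infty$. Since $\la z|\gamma|z\ra\to f^{in}$ in $L^1$, this shows that $m_1(0)\to f^{in}$ in the sense of distributions.

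Second, take $c_j=\la v_j,(|x|^2+|p|^2)v_j\ra$. Since $\Tr((|x|^2+|p|^2)^2\gamma)\le CN$, this gives the moment bound.

Third, take $c_j=\log((1-\lambda_j)/\lambda_j)$. This is allowed because $\sum_j\sqrt{\lambda_j}\le CN$, by \eqref{BL} and the Gaussian decay of $\la z|\gamma|z\ra$. Up to an additive constant, $\sum_jc_j\nu_j$ is minus the logarithm of the probability of $(\nu_j)$. Hence $S(\rho_N^{in})=\Tr s(\gamma)+O(N^{3/4})$. Finally, $\lambda_j$ is the mean of $f^{in}$ for the probability measure $N|\la z|v_j\ra|^2dz$. Jensen's inequality gives $\Tr s(\gamma)\ge N\int s(f^{in})dz$, and \eqref{HypS} follows.
\end{proof}

\section{Coherent states and T\"oplitz operators}\label{A-Toep}

Let $(\mathbf e_\alpha)$ be the canonical basis of $\bC^q$. For $z=(x,\xi,\alpha)$, set
$$
|z\ra(y):=(\pi\eps)^{-d/4}e^{-|y-x|^2/2\eps}e^{i\xi\cdot y/\eps}\,\mathbf e_\alpha\,.
$$
We use the following standard facts; see for instance Appendix B of \cite{GMP}. Under \eqref{Scal},
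$$
\Op(1)=I\,,\qquad\|\Op(a)\|\le\|a\|_{L^\infty}\,,\qquad\|\Op(a)\|_{tr}\le N\|a\|_{L^1}\,,
$$
and $M_2(m_1)=\Tr((|x_1|^2+|p_1|^2)\rho_N)+d\eps$. The Weyl symbol of $\Op(a)$ is $G_\eps*a$, where $G_\eps:=(\pi\eps)^{-d}e^{-|z|^2/\eps}$. Thus, for each $\alpha$, the integral kernel of $\Op(a)$ is
\begin{equation}\label{Kernel}
\eps^{-d}k\Big(\frac{x+x'}2,\frac{x-x'}\eps\Big)\,,\qquad k(x,Y):=\frac1{(2\pi)^d}\int(G_\eps*a)(x,\xi)e^{i\xi\cdot Y}d\xi\,.
\end{equation}
If $0\le\gamma\le1$ and $\psi\ge0$ is concave on $[0,1]$, Jensen's inequality gives the Berezin--Lieb bound
\begin{equation}\label{BL}
\Tr\psi(\gamma)=N\int\la z|\psi(\gamma)|z\ra dz\le N\int\psi(\la z|\gamma|z\ra)dz\,.
\end{equation}

\begin{Lem}\label{L-Comm}
Let $a\in C_c^\infty(\Gamma)$ and $U_{\alpha\beta}\in C^2_b(\bR^d)$. In operator norm,
$$
\frac i\eps\Big[\frac{|p|^2}{2\mu_\alpha},\Op(a)\Big]=\Op(\mu_\alpha^{-1}\xi\cdot\nabla_xa)+O(\eps)\,,
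$$
and
$$
\frac i\eps[U_{12},\Op(a)_1]=-N^2\iint\nabla U_{\alpha\alpha'}(x-x')\cdot\nabla_\xi a(z)\,|z,z'\ra\la z,z'|\,dzdz'+O(\sqrt\eps)\,.
$$
The constants depend on $\|\nabla^2U\|_{L^\infty}$, and are uniform for $a$ in bounded subsets of $C_c^\infty$.
\end{Lem}

\begin{proof}
The first commutator has Weyl symbol
$$
\mu_\alpha^{-1}\xi\cdot\nabla_x(G_\eps*a)=\mu_\alpha^{-1}G_\eps*\big(\xi\cdot\nabla_xa-\tfrac12\eps\nabla_\xi\cdot\nabla_xa\big)\,,
$$
which proves the first formula.

For the second, Taylor's formula in the kernel \eqref{Kernel} and Schur's test give
$$
\frac i\eps[U_{12},\Op(a)_1]=-(\nabla U)_{12}\cdot\Op(\nabla_\xi a)_1+O(\eps)\,.
$$
Insert $\Op(1)=I$ for the second particle. The remaining error is
$$
N^2\iint\nabla_\xi a(z)\cdot|w_{zz'}\ra\la z,z'|\,dzdz'\,,\qquad w_{zz'}:=\big((\nabla U)_{12}-\nabla U_{\alpha\alpha'}(x-x')\big)|z,z'\ra\,.
$$
Plancherel's theorem in $(\xi,\xi')$, followed by the Gaussian integration in $(x,x')$, shows that
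$$
N^2\iint|\la w_{zz'},\phi\ra|^2dzdz'\le C\eps\|\nabla^2U\|_{L^\infty}^2\|\phi\|^2\,.
$$
Since $N^2\iint|\la z,z'|\phi\ra|^2dzdz'=\|\phi\|^2$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\end{document}
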